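\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\title{The Hasse principle for universal torsors on del Pezzo surfaces over a function field in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over the function field of any complex surface, we construct del Pezzo surfaces of degrees $2$, $3$ and $4$ which have no zero-cycle of degree one, although one of their universal torsors has points everywhere locally. The analogue over these fields of the conjecture of Colliot-Th\'el\`ene and Sansuc thus fails for del Pezzo surfaces in exactly these three degrees. The associated fourfolds carry an integral Hodge class of degree one on the fibres, and no such class is algebraic.

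\medskip
\noindent\textbf{Keywords.} Del Pezzo surfaces; universal torsors; Hasse principle; elementary obstruction; unramified cohomology; integral Hodge conjecture.

\noindent\textbf{MSC.} 14G05; 14G12; 14J26; 14C25; 14C30.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth, projective, geometrically rational surface over a field $K$ of characteristic zero, and let $\overline X=X\times_K\overline K$. The Galois lattice $\Pic\overline X$ is the character group of a $K$-torus $T_X$. A torsor $\cT\to X$ under $T_X$ is called \emph{universal} if its class maps to the identity under
$$H^1(X,T_X)\to \operatorname{Hom}(\Pic\overline X,\Pic\overline X).$$
Such a torsor exists if and only if the elementary obstruction of $X$ vanishes, and every $K$-point of $X$ lifts to some universal torsor \cite{CTS87}.

Over a number field, there is no Brauer--Manin obstruction to the Hasse principle for $X$ if and only if some universal torsor has points in all completions \cite{CTS87}. Colliot-Th\'el\`ene and Sansuc conjectured that $X$ then has a rational point. Over global fields of positive characteristic, Tian \cite{Ti25} has established a local-global principle for zero-cycles on such surfaces.

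Now let $K$ be the function field of a surface over an algebraically closed field $k$ of characteristic zero. Write $\Omega_K$ for the set of nontrivial valuations of $K$, of any rank, which are trivial on $k$, and $K_v$ for the henselization at $v$. For linear algebraic groups, $K$ behaves much like a totally imaginary number field \cite{CTGP04,dJHS11}. Borovoi, Colliot-Th\'el\`ene and Skorobogatov \cite{BCTS08} asked for which fields and varieties the elementary obstruction is the only obstruction to rational points. Over $K$, they proved that it is so for homogeneous spaces, with connected stabilizers, of connected linear groups without $E_8$ factor. For rational surfaces, the analogue over $K$ of the above conjecture is the following statement.

\begin{itemize}
\item[$(*)$] \emph{If $X$ has a universal torsor $\cT$ with $\cT(K_v)\neq\emptyset$ for all $v\in\Omega_K$, then $X(K)\neq\emptyset$.}
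\end{itemize}

Statement $(*)$ holds for del Pezzo surfaces of degree $1$, which always have a rational point. It also holds in degree at least $5$, where the existence of a universal torsor suffices (Remark \ref{large}). In particular, the quadric surfaces of Auel and Suresh \cite{AS24}, which violate the Hasse principle over $K$, do not contradict it. Colliot-Th\'el\`ene and Madore \cite{CTM04} found del Pezzo surfaces of degrees $2$, $3$, $4$ with no zero-cycle of degree one over fields of cohomological dimension one, but their fields are obtained from infinite towers of extensions.

We show that $(*)$ fails in each of the three remaining degrees, over every such field $K$, and even for zero-cycles.

\begin{theo}\label{main}
Let $k$ be an algebraically closed field of characteristic zero and let $K$ be the function field of a surface over $k$. Let $d\in\{2,3,4\}$. Put $\ell=3$ if $d=3$, and $\ell=2$ otherwise. There exist a del Pezzo surface $X$ of degree $d$ over $K$ and a universal torsor $\cT\to X$ such that:
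\begin{itemize}
\item[\rm(i)] $\cT(K_v)\neq\emptyset$ for every $v\in\Omega_K$;
\item[\rm(ii)] the degree of every closed point of $X$ is divisible by $\ell$.
\end{itemize}
\end{theo}

Over $K=k(x,y)$ the surfaces are explicit and are defined over $\Q(x,y)$. Put
\begin{equation}\label{deff}
N=864,\qquad f=x^N+x^{-N}+\frac{xy}{5(1+y)^2}.
\end{equation}
In degree $4$ we take
\begin{equation}\label{X4}
\begin{aligned}
yx_0^2+(f-2)x_1^2+(f+2)x_2^2+x_3^2+x_4^2&=0,\\
(f-2)x_1^2+2(f+2)x_2^2+3x_3^2+4x_4^2&=0.
\end{aligned}
\end{equation}
In degree $3$, with $L=K[\theta]/(\theta^3-3\theta-f)$, we take
\begin{equation}\label{X3}
yx_0^3+\operatorname{Tr}_{L/K}\bigl((x_1+x_2\theta+x_3\theta^2)^3\bigr)=0.
\end{equation}
In degree $2$ we take, in $\PP(1,1,1,2)$,
\begin{equation}\label{X2}
(f+2)x_3^2=yx_0^4+(f-2)^2x_1^4+x_2^4.
\end{equation}

Hodge theory does not detect the absence of a zero-cycle of degree one either.

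\begin{theo}\label{hodge}
Let $S$ be a smooth connected projective complex surface, and let $X/\C(S)$ be as in Theorem \ref{main}. Let $\cX$ be a smooth connected projective fourfold with a morphism $\cX\to S$ whose generic fibre is $X$. Then there is a Hodge class in $H^4_{\rm Betti}(\cX,\Z(2))$ of degree one on a general fibre, whereas every algebraic class has fibre degree divisible by $\ell$.
\end{theo}

For $S=\PP^2$, this gives rationally connected fourfolds for which the integral Hodge conjecture fails, at the prime $3$ when $d=3$. The first rationally connected counterexamples are due to Colliot-Th\'el\`ene and Voisin \cite{CTV12}. The first in dimension four, at the prime $2$, are due to Schreieder \cite{Sch19}.

Our surfaces are twists of surfaces over $k$ by the product of a dihedral group and a cyclic group. In Section \ref{lift} we enlarge the dihedral factor so that the action lifts to the universal torsor, with fixed points for suitable subgroups. In Section \ref{three} we choose the twist so that these fixed points provide local points. Closed points of degree prime to $\ell$ are then excluded by a valuation which is \emph{not} trivial on $k$. Theorems \ref{main} and \ref{hodge} are proved in Section \ref{proofs}.

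Detecting an everywhere unramified obstruction by degenerating the constants is an idea of Gabber \cite[Appendix]{CT02}. Related arguments appear in \cite{To13,BO20,AS24}. Removing ramification by a perturbation of a monomial equation is a device used in \cite{Sch19}. Lifts of group actions to universal torsors are studied by Hassett and Tschinkel \cite{HT23}.

\section{Group actions on universal torsors}\label{lift}

\subsection{Over an algebraically closed field}

Let $k$ be algebraically closed of characteristic zero. Fix primitive roots of unity $\zeta_M\in k$ with $\zeta_{MM'}^{M'}=\zeta_M$. For $M\geq2$, let $D_M$ be the group of automorphisms of the variety $\G_m$ generated by
$$\alpha(z)=z^{-1},\qquad \alpha'(z)=\zeta_Mz^{-1}.$$
It is dihedral of order $2M$, with relations $\alpha^2=\alpha'^2=(\alpha'\alpha)^M=1$. If $M$ divides $M'$, there is a surjection $D_{M'}\to D_M$ which respects these generators.

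Let $n,m\geq2$, and let $G=D_n\times\mu_m$ act on a smooth projective rational $k$-surface $Y$. Denote by $\iota,\iota',\tau$ the elements $\alpha,\alpha',\zeta_m$ of $G$, and put $\sigma=\iota'\iota$. Throughout this section we assume:

\begin{itemize}
\item[(H)] There are connected curves $C_\iota,C_{\iota'},C_\tau\subset Y$, fixed pointwise by $\iota,\iota',\tau$ respectively, any two of which meet.
\end{itemize}

Let $T=T_Y$ and let $V\to Y$ be the universal torsor. The group $G$ acts on $T$. A \emph{lift} of $g\in G$ is an automorphism $\tilde g$ of $V$ above $g$ such that $\tilde g(sq)=g(s)\tilde g(q)$ for $s\in T$ and $q\in V$. Lifts exist, because a $T$-torsor over $Y$ is determined by its type. Since $Y$ is projective, two lifts of $g$ differ by an element of $T(k)$. The pairs $(g,\tilde g)$ thus form an extension
$$1\to T(k)\to\widetilde G\to G\to1.$$
If $q\in V(k)$ lies above $c\in Y(k)$, the stabilizer of $q$ in $\widetilde G$ maps isomorphically onto the stabilizer of $c$ in $G$.

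\begin{lem}\label{move}
Let $C\subset Y$ be a connected curve fixed pointwise by $g\in G$. If a lift $\tilde g$ fixes a point of $V$ above $C$, then it fixes a point above each $k$-point of $C$.
\end{lem}

\begin{proof}
Let $e$ be the order of $g$. Since $\tilde g$ has a fixed point, $\tilde g^e=1$. Define a morphism $a:V|_C\to T$ by $\tilde g(q)=a(q)q$. It takes values in the kernel of the norm $s\mapsto\prod_{i=0}^{e-1}g^i(s)$. As $V|_C$ is connected and $a$ takes the value $1$, the image of $a$ lies in the identity component of this kernel. This component is the image of $s\mapsto s\,g(s)^{-1}$, as one checks on rational cocharacters. For any $k$-point $q$ above $C$ we may therefore write $a(q)=s\,g(s)^{-1}$. Then $\tilde g(sq)=g(s)a(q)q=sq$.
\end{proof}

\begin{prop}\label{action}
Let $N$ be a multiple of $2n^2m$ and let $\Gamma=D_N\times\mu_m$. The projection $\Gamma\to G$ lifts to a homomorphism $h:\Gamma\to\widetilde G$ such that $\langle\alpha\rangle\times\mu_m$ fixes a point of $V$ above $C_\iota\cap C_\tau$, and $\langle\alpha'\rangle\times\mu_m$ fixes a point of $V$ above $C_{\iota'}\cap C_\tau$.
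\end{prop}

\begin{proof}
Choose $q_1\in V(k)$ above $C_\iota\cap C_\tau$, and let $\tilde\iota$ and $\tilde\tau$ be the lifts which fix $q_1$. By Lemma \ref{move}, $\tilde\tau$ fixes a point $q_2$ above $C_{\iota'}\cap C_\tau$. Let $\tilde\iota'$ be the lift of $\iota'$ which fixes $q_2$. The stabilizers of $q_1$ and $q_2$ inject into $G$. Hence $\tilde\iota^2=\tilde\iota'^2=\tilde\tau^m=1$, and $\tilde\tau$ commutes with $\tilde\iota$ and $\tilde\iota'$. It remains to choose $q_2$ so that $\rho=\tilde\iota'\tilde\iota$ satisfies $\rho^N=1$.

Let $\chi:G\to\{\pm1\}$ be the character with $\chi(\iota)=\chi(\iota')=-1$ and $\chi(\tau)=1$. Put
$$B=\{s\in T(k):\ g(s)=s^{\chi(g)}\text{ for all }g\in G\}.$$
The element $b=\rho^n$ lies in $T(k)$. It lies in $B$, because $\tilde\tau$ centralizes $\rho$, while $\tilde\iota$ and $\tilde\iota'$ conjugate $\rho$ to its inverse. The image $B_0\subset B$ of the endomorphism $s\mapsto\prod_{g\in G}g(s)^{\chi(g)}$ of $T(k)$ is divisible and contains $b^{|G|}$. So there is $s\in B_0$ with $(s^{2n}b)^{|G|}=1$.

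Replace $q_2$ by $sq_2$, which is still fixed by $\tilde\tau$. This replaces $\tilde\iota'$ by $s\tilde\iota's^{-1}=s^2\tilde\iota'$, hence $\rho$ by $s^2\rho$. Since $\sigma(s)=s$, it replaces $b$ by $s^{2n}b$. The new $\rho$ has order dividing $n|G|=2n^2m$.
\end{proof}

\subsection{Twisted forms}

Fix $N$ and $h$ as in Proposition \ref{action}, and let $F$ be a field containing $k$. If $\Gamma$ acts on a quasi-projective $k$-variety $W$ and $P$ is a $\Gamma$-torsor over $F$, write ${}^PW=(W_F\times_FP)/\Gamma$ for the twist. A point of $W$ fixed by a subgroup $\Gamma'\subset\Gamma$ defines an $F$-morphism
\begin{equation}\label{fixed}
P/\Gamma'\to{}^PW.
\end{equation}

For $f\in F$ with $f\neq\pm2$, the equation $z^M+z^{-M}=f$ defines a $D_M$-torsor $Q_M(f)$ over $F$. The maps $z\mapsto z^{M'/M}$ make these torsors into a projective system. For $y\in F^*$, put
$$P=Q_N(f)\times_F\operatorname{Spec}F[t]/(t^m-y),\qquad X(f,y)={}^PY,\qquad\cT(f,y)={}^PV.$$
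The torus ${}^PT$ has character group $\Pic\overline{X(f,y)}$, and $\cT(f,y)\to X(f,y)$ is a torsor under this torus. It is universal, since it is so over $\overline F$.

\begin{prop}\label{points}
The variety $\cT(f,y)$ has an $F$-point in each of the following cases:
\begin{itemize}
\item[\rm(i)] one of $Q_N(f)/\langle\alpha\rangle$ and $Q_N(f)/\langle\alpha'\rangle$ has an $F$-point;
\item[\rm(ii)] $y$ is an $m$-th power in $F$;
\item[\rm(iii)] $F$ has transcendence degree at most one over $k$.
\end{itemize}
\end{prop}

\begin{proof}
Case (i) follows from Proposition \ref{action} and (\ref{fixed}).

In case (iii), the surface $X(f,y)$ has an $F$-point, for instance by \cite{GHS03}. The fibre of $\cT(f,y)$ above this point is a torsor under a torus. It is trivial because $F$ has cohomological dimension at most one.

In case (ii), $\cT(f,y)$ is the twist of $V$ by the $D_N$-torsor $Q_N(f)$. We compare it with a twist which has an obvious point. Write $\tilde\iota=h(\alpha)$ and $\tilde\iota'=h(\alpha')$, and choose $c\in C_\iota\cap C_{\iota'}$. By Lemma \ref{move}, $\tilde\iota$ fixes a point $q_0$ above $c$, and $\tilde\iota'$ fixes a point $s_0q_0$ with $s_0\in T(k)$. Let $j$ be the lift of $\iota'$ which fixes $q_0$. Then $\tilde\iota'=s_0js_0^{-1}$ and $(j\tilde\iota)^n=1$. For $s\in T(k)$ we have
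$$(sjs^{-1}\tilde\iota)^n=\nu(s),\qquad\text{where }\nu(s)=\prod_{i=0}^{n-1}\sigma^i\bigl(s\,\iota'(s)^{-1}\bigr).$$
Let $H\subset T(k)$ be the inverse image of the torsion subgroup under the endomorphism $\nu$. It contains $s_0$. It is divisible, since any root of an element of $H$ lies in $H$.

Put $\widehat D=\varprojlim D_M$. Each $s\in H$ defines a continuous homomorphism $h_s:\widehat D\to\widetilde G$ with finite image, by $h_s(\alpha)=\tilde\iota$ and $h_s(\alpha')=sjs^{-1}$. All the $h_s$ induce the same map to $G$. The function $c_s(\delta)=h_s(\delta)h_1(\delta)^{-1}$ is a continuous cocycle on $\widehat D$ with values in $T(k)$. It is determined by
$$c_s(\alpha)=1,\qquad c_s(\alpha')=s\,\iota'(s)^{-1},$$
so that $c_{ss'}=c_sc_{s'}$.

The system $(Q_M(f))_M$ gives a homomorphism $\varphi:\operatorname{Gal}(\overline F/F)\to\widehat D$. Let $\cT_s$ be the twist of $V$ by $h_s\circ\varphi$. It is the twist of the torsor $\cT_1\to X(f,y)$ by the class of $c_s\circ\varphi$ in $H^1(F,{}^PT)$. The resulting map
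$$H\to H^1(F,{}^PT)$$
is a homomorphism. Its source is divisible, and its target is killed by $|G|$, by Hilbert's Theorem 90. It is therefore zero. Thus $\cT(f,y)=\cT_{s_0}$ is isomorphic to $\cT_1$. The latter has an $F$-point, because $h_1(\widehat D)$ fixes $q_0$.
\end{proof}

\section{Three del Pezzo surfaces over $k(x,y)$}\label{three}

\subsection{Construction}

We consider the following del Pezzo surfaces $Y$ of degree $d$ over $k$, with an action of $G=D_n\times\mu_m$. In each case $\tau$ multiplies $x_0$ by $\zeta_m$ and fixes the other coordinates.

\begin{itemize}
\item For $d=4$, take $n=m=2$ and
$$Y=\Bigl\{\sum_{i=0}^4x_i^2=\sum_{i=0}^4i\,x_i^2=0\Bigr\}\subset\PP^4.$$
The involutions $\iota$ and $\iota'$ change the signs of $x_1$ and $x_2$ respectively.
\item For $d=3$, take $n=m=3$ and
$$Y=\{x_0^3+x_1^3+x_2^3+x_3^3=0\}\subset\PP^3.$$
The involution $\iota$ exchanges $x_1$ and $x_2$, and $\iota'$ exchanges $x_2$ and $x_3$.
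\item For $d=2$, take $n=2$, $m=4$ and
$$Y=\{x_3^2=x_0^4+x_1^4+x_2^4\}\subset\PP(1,1,1,2).$$
The involutions $\iota$ and $\iota'$ change the signs of $x_1$ and $x_3$ respectively.
\end{itemize}

Each of $\iota,\iota',\tau$ fixes pointwise an ample divisor, given by an equation $x_i=0$ or $x_i=x_j$. Ample divisors on $Y$ are connected and any two of them meet, so (H) holds. The subgroup
$$A=\langle\sigma\rangle\times\langle\tau\rangle\subset G$$
is an $\ell$-group.

\begin{lem}\label{free}
Over an algebraically closed field of characteristic $5$, the same formulas define an action of $A$ on $Y$ with no fixed point.
\end{lem}

\begin{proof}
For $d=4$, the fixed locus of $A$ in $\PP^4$ consists of the point $(1:0:0:0:0)$ and the lines $x_0=x_3=x_4=0$ and $x_0=x_1=x_2=0$. None of these meets $Y$.

For $d=3$, the fixed points in $\PP^3$ are $(1:0:0:0)$ and the points $(0:1:\omega:\omega^2)$ with $\omega^3=1$. The cubic form takes the values $1$ and $3$ there.

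For $d=2$, a fixed point would lie above one of the three coordinate points of the plane with coordinates $(x_0:x_1:x_2)$. Above each of them there are two points of $Y$. They are exchanged by $\tau$ for $(1:0:0)$, and by $\sigma$ for the other two.
\end{proof}

The integer $2n^2m$ equals $16$, $54$ or $32$, and so divides $N=864$. For the rest of this section, let $K=k(x,y)$, let $f$ be as in (\ref{deff}), and put $X=X(f,y)$ and $\cT=\cT(f,y)$.

The surface $X$ is the twist of $Y$ by the $G$-torsor $Q_n(f)\times\{t^m=y\}$. On $Q_2(f)$ we have $(z\mp z^{-1})^2=f\mp2$. On $Q_3(f)$ the function $\theta=z+z^{-1}$ satisfies $\theta^3-3\theta=f$. This gives the equations (\ref{X4}), (\ref{X3}) and (\ref{X2}).

\subsection{Local points}

\begin{prop}\label{local}
For every $v\in\Omega_K$ we have $\cT(K_v)\neq\emptyset$.
\end{prop}

\begin{proof}
Let $O_v$ be the valuation ring of $K_v$ and $\kappa$ its residue field. A bar denotes reduction to $\kappa$. The field $\kappa$ contains $k$ and has transcendence degree at most one over it.

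If $v(1+y)>0$, then $y$ is an $m$-th power in $K_v$, and Proposition \ref{points}(ii) applies. Assume from now on that $v(1+y)\leq0$, and write
$$f=x^N+x^{-N}+\eta x,\qquad\eta=\frac{y}{5(1+y)^2}.$$
Then $v(\eta)\geq0$, and $v(\eta)>0$ if $v(y)\neq0$. There are four cases.

\emph{Case 1: $v(x)\neq0$.} Then $v(f)<0$, and $f$ is the product of $x^N$ or $x^{-N}$ by a unit with residue $1$. By Hensel's lemma, $r^2-r+f^{-2}=0$ has a root $r\in O_v$ with $\bar r=1$. The element $u=rf$ satisfies $u+u^{-1}=f$ and is an $N$-th power in $K_v$. So $Q_N(f)$ has a $K_v$-point, and Proposition \ref{points}(i) applies.

In the remaining cases $v(x)=0$, so that $f\in O_v$.

\emph{Case 2: $\bar f=\pm2$.} The quotient $Q_N(f)/\langle\alpha\rangle$ has equation $R(\theta)=f$, where $R$ is the monic polynomial with $R(z+z^{-1})=z^N+z^{-N}$. We have $R(2)=2$ and $R'(2)=N^2\neq0$. If $\bar f=2$, Hensel's lemma gives a $K_v$-point of this quotient. The substitution $z=\zeta_{2N}z'$ identifies $Q_N(f)/\langle\alpha'\rangle$ with $Q_N(-f)/\langle\alpha\rangle$, which deals with $\bar f=-2$. Again Proposition \ref{points}(i) applies.

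\emph{Case 3: $\bar f\neq\pm2$ and $v(y)\neq0$.} The equation of $Q_N(f)$ defines a finite \'etale $O_v$-scheme. Since $\bar\eta=0$, its special fibre has the point $z=\bar x$. This point lifts, and Proposition \ref{points}(i) applies.

\emph{Case 4: $\bar f\neq\pm2$ and $v(y)=0$.} The torsor $P$ extends to a $\Gamma$-torsor over $O_v$. Twisting $V$ by it gives a smooth $O_v$-model of $\cT$ with special fibre $\cT(\bar f,\bar y)$. This fibre has a $\kappa$-point by Proposition \ref{points}(iii), and the point lifts to $O_v$.
\end{proof}

\subsection{Degrees of closed points}

\begin{prop}\label{index}
Every closed point of $X$ has degree divisible by $\ell$.
\end{prop}

\begin{proof}
Extend the $5$-adic valuation of $\Q$ to a valuation $w$ of $k$, with ring $O$ and value group $\Delta$. Its residue field $k_0$ is algebraically closed of characteristic $5$. Extend $w$ to $K$ by
$$w\Bigl(\sum a_{ij}x^iy^j\Bigr)=\min_{a_{ij}\neq0}\,(w(a_{ij}),i,j)\in\Delta\times\Z\times\Z,$$
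for the lexicographic order. The residue field is still $k_0$, and
$$w(f)=(-w(5),1,1)<0,\qquad w(y)=(0,0,1).$$
As in Case 1 above, the henselization $K_w$ contains an element $u$ with $u+u^{-1}=f$ and $w(u)=w(f)$. The last two coordinates of $w$ show that $u$ and $y$ are linearly independent in $K_w^*/K_w^{*\ell}$.

Suppose that $X$ has a closed point of degree prime to $\ell$. Then $X(E)\neq\emptyset$ for some finite extension $E/K_w$ of degree prime to $\ell$. Taking norms, we see that $u$ and $y$ remain independent in $E^*/E^{*\ell}$. Since $n$ and $m$ are powers of $\ell$, Kummer theory shows that
$$E'=E[z,t]/(z^n-u,\ t^m-y)$$
is a field, Galois over $E$ with group $A$. The $G$-torsor which defines $X_E$ is induced from the $A$-torsor $\operatorname{Spec}E'$. An $E$-point of $X$ therefore gives an $A$-equivariant $k$-morphism $\operatorname{Spec}E'\to Y$.

The equations of $Y$ define a projective $O$-scheme $\mathcal Y$ with an action of $A$. The valuation $w$ extends uniquely to $E'$, so its ring $O'$ is stable under $A$. By properness, our morphism extends to an equivariant $O$-morphism $\operatorname{Spec}O'\to\mathcal Y$. The residue field of $O'$ is $k_0$, on which $A$ acts trivially. The image of the closed point is thus an $A$-fixed point of $\mathcal Y(k_0)$. This contradicts Lemma \ref{free}.
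\end{proof}

\section{Proof of Theorems \ref{main} and \ref{hodge}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
For $K=k(x,y)$, apply Propositions \ref{local} and \ref{index}.

In general, write $K=k(S)$ with $S$ smooth and projective. Let $S'$ be the blow-up of $S$ at one point, with exceptional curve $E$. Choose a very ample divisor $D$ on $S$ such that $D-E$ is very ample on $S'$. General linear projections give finite morphisms $S\to\PP^2$ and $S'\to\PP^2$, of degrees $D^2$ and $D^2-1$. One of these degrees is prime to $\ell$. Hence $K$ is an extension of $k(x,y)$ of degree prime to $\ell$.

Extend the scalars of $X$ and $\cT$ from $k(x,y)$ to $K$. Property (ii) is preserved because the degree is prime to $\ell$. Property (i) is preserved because each $v\in\Omega_K$ restricts to an element of $\Omega_{k(x,y)}$, whose henselization embeds in $K_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
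Let $K=\C(S)$ and $T=T_X$. We use \'etale motivic cohomology. For a smooth variety $W$ over a field of characteristic zero, there is a functorial exact sequence \cite[Theorem 1.1]{Ka96}
\begin{equation}\label{kahn}
0\to CH^2(W)\to H^4(W,\Z(2))\to H^3_{nr}(W,\Q/\Z(2))\to0.
\end{equation}
Here $H^3_{nr}(W,\Q/\Z(2))$ is the group of classes over the function field of $W$ whose residues vanish at all codimension one points of $W$.

\emph{Step 1: a class of degree one on $X$.} Let $W$ be a smooth connected $K$-variety and let $\pi:X\times_KW\to W$ be the projection. Over a finite extension of $K$, the surface $X$ is a blow-up of $\PP^2$ at rational points. The projective bundle and blow-up formulas hold with rational and with finite coefficients, hence integrally. They show that, \'etale locally on $W$, the complex $R\pi_*\Z(2)$ is the sum of $\Z(2)$, $\Pic\overline X\otimes\G_m[-3]$ and $\Z[-4]$. Identifying $\Pic\overline X$ with its dual by the intersection form, we obtain natural isomorphisms
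$$\tau_{\leq2}R\pi_*\Z(2)=\Z(2),\qquad R^3\pi_*\Z(2)=T,\qquad R^4\pi_*\Z(2)=\Z.$$
The Leray spectral sequence then gives maps, functorial in $W$,
$$H^4(X\times_KW,\Z(2))\xrightarrow{\ \deg\ }\Z\xrightarrow{\ \partial\ }H^2(W,T),\qquad\Phi:\ker(\deg)\to H^1(W,T),$$
with $\partial\circ\deg=0$. If $F/K$ is finite, then $F$ has cohomological dimension two, so $H^i(F,\Z(2))=H^{i-1}(F,\Q/\Z(2))=0$ for $i\geq4$. Hence for $W=\operatorname{Spec}F$ the map $\Phi$ is an isomorphism, and the image of $\deg$ is the kernel of $\partial$.

Since $\cT$ is universal, we have $\overline K[\cT]^*=\overline K^*$ and $\Pic\overline{\cT}=0$ \cite[\S2.1]{CTS87}. By the Hochschild--Serre spectral sequence, $H^1(K,T)\to H^1(\cT,T)$ is bijective and $H^2(K,T)\to H^2(\cT,T)$ is injective.

The graph of $\cT\to X$ has a class $\lambda\in H^4(X\times_K\cT,\Z(2))$ of degree one. So $\partial(1)$ vanishes in $H^2(\cT,T)$, hence in $H^2(K,T)$. There is therefore a class $\xi\in H^4(X,\Z(2))$ of degree one. The element $\Phi(\xi_{\cT}-\lambda)$ of $H^1(\cT,T)$ comes from $H^1(K,T)$. After changing $\xi$ by a class of degree zero, we may assume that
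\begin{equation}\label{norm}
\Phi(\xi_{\cT}-\lambda)=0.
\end{equation}

\emph{Step 2: its image is unramified on $\cX$.} Let $\gamma\in H^3_{nr}(X,\Q/\Z(2))$ be the image of $\xi$. Let $F/K$ be a finite extension with $\cT(F)\neq\emptyset$. Pull back (\ref{norm}) along an $F$-point of $\cT$. Since $\Phi$ is injective over $F$, we find that $\xi_F$ is the class of an $F$-point of $X$. By (\ref{kahn}), $\gamma$ vanishes over $F(X)$.

The residues of $\gamma$ vanish along the prime divisors of $\cX$ which dominate $S$. Any other prime divisor defines a valuation of $\C(\cX)=K(X)$ whose restriction $v$ to $K$ lies in $\Omega_K$. By Theorem \ref{main}(i), the field $K_v$ contains a finite extension $F$ of $K$ with $\cT(F)\neq\emptyset$. The henselization of $K(X)$ along the divisor contains $F(X)$, so $\gamma$ vanishes over it, and the residue is zero. Thus $\gamma\in H^3_{nr}(\cX,\Q/\Z(2))$.

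\emph{Step 3: the Hodge class.} By (\ref{kahn}), $\gamma$ lifts to $\xi'\in H^4(\cX,\Z(2))$. The difference $\xi'|_X-\xi$ is the class of a zero-cycle on $X$. Subtracting the closure of this cycle, we may assume that $\xi'|_X=\xi$. As $\gamma$ is torsion, there is an integer $M>0$ such that $M\xi'$ is the class of a cycle $Z$ on $\cX$. This cycle has degree $M$ over $S$.

The Betti cycle class map extends to a homomorphism
$$H^4(\cX,\Z(2))\to H^4_{\rm Betti}(\cX,\Z(2));$$
see \cite{RS16}. The image $\beta$ of $\xi'$ satisfies $M\beta=[Z]$. It is therefore an integral Hodge class of degree one on a general fibre. On the other hand, by Theorem \ref{main}(ii), every surface in $\cX$ has degree over $S$ divisible by $\ell$.
\end{proof}

\begin{rema}\label{large}
We recall why a del Pezzo surface $X$ of degree at least $5$ with a universal torsor has a rational point. In degrees $5$ and $7$, and for the blow-up of the plane at one point, a rational point always exists. In degree $6$, the surface compactifies a torsor under a torus, and \cite[Lemma 2.1(iv)]{BCTS08} applies. In the remaining cases, $X$ is a Severi--Brauer surface or the Weil restriction of a conic over a quadratic \'etale algebra. The corresponding Brauer class vanishes, because $\Br F\to\Br F(X)$ is injective for every finite extension $F/K$ \cite[Lemma 2.1(iii)]{BCTS08}.
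\end{rema}

\begin{rema}
The reciprocity obstructions of Colliot-Th\'el\`ene, Parimala and Suresh \cite[\S2.3]{CTPS16} do not explain our examples. Unramified classes of degree at most one on $X$ are constant, and those of degree at least three evaluate to zero over each $K_v$. Every class in $\Br X$ is algebraic, and so becomes constant on $\cT$. Local points which come from $\cT$ thus satisfy all the reciprocity laws.
\end{rema}

\begin{rema}
The proof of Proposition \ref{index} uses a nontrivial valuation of the field of constants. It says nothing about the conjecture over number fields, nor about its analogue for function fields of surfaces over $\overline{\mathbb F}_p$.
\end{rema}

\end{document}
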